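\documentclass[12pt,reqno]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{a4wide}
\usepackage{parskip}
\usepackage{tikz}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcounter{pg}[section]
\renewcommand{\thepg}{\S\arabic{section}.\arabic{pg}}
\newcommand{\pg}[1]{\par\bigskip\refstepcounter{pg}\noindent\textbf{\thepg\ #1}\ }

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\tD}{\widetilde{D}}
\newcommand{\tY}{\widetilde{Y}}
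\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\tpi}{\widetilde{\pi}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\sHom}{R\mathcal{H}om}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\perf}{\operatorname{perf}}
\newcommand{\Cone}{\operatorname{Cone}}

\title{Inequivalent strongly crepant categorical\\ resolutions via braid monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We disprove Kuznetsov's conjecture that all strongly crepant categorical
resolutions of a variety are equivalent. We give a Fano fourfold and an
affine fourfold, both with terminal singularities of the form $uv=f_0f_1$,
each of which has infinitely many strongly crepant categorical resolutions
that are pairwise inequivalent as triangulated categories. These resolutions
are admissible subcategories in the derived category of a single smooth
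variety, and Zariski-locally they all agree with an ordinary small
resolution. They differ by the monodromy of a braid around a loop in the
singular locus. There are similar examples in every higher dimension.
\end{abstract}

\section{Introduction}

\pg{} Take a curve $Z$ with two smooth components meeting in two points, and
remove each of these points in turn. This gives two open sets which cover $Z$
and whose overlap has two connected pieces. We can therefore reassemble
$\perf(Z)$ incorrectly, gluing by the identity over one piece and by a shift
over the other. Nothing changes locally, but the skyscraper sheaf of a point,
carried once around the curve, returns in a different degree. This
construction accounts for the factor $H^1(Z,\Z)$ in To\"en's derived Brauer
group \cite{Toen}, a factor which vanishes for normal varieties. We will see
that it reappears when $Z$ is the singular locus of a normal variety, and
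that it then destroys the uniqueness of crepant resolutions.

\pg{}\label{pg:conj} We work over $\C$, and all functors between derived
categories are derived. Let $X$ be a variety with rational Gorenstein
singularities and let $\tpi\colon\tY\to X$ be a resolution. An admissible
subcategory $\CC\subset D^b(\tY)$ which contains $\tpi^*\perf(X)$, together
with the functors $\tpi^*$ and $\tpi_*$, is a \emph{categorical resolution}
of $X$ in the sense of Kuznetsov \cite[Section 3]{Kuz}. Call a subcategory
\emph{$X$-linear} if it is closed under tensor product with $\tpi^*\perf(X)$,
and write
\[\HH(F,G)=\tpi_*\sHom(F,G)\in D^b(X).\]
An $X$-linear categorical resolution is \emph{strongly crepant} if the
identity is a relative Serre functor, which means that there are bifunctorial
isomorphisms
\[\sHom(\HH(F,G),\OO_X)\cong\HH(G,F),\qquad F,G\in\CC .\]
The derived category of a crepant resolution is the basic example. Kuznetsov
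made the following conjecture.

\textbf{Conjecture} \cite[Conjecture 4.10]{Kuz}\textbf{.} \emph{A strongly
crepant categorical resolution is minimal, that is, it embeds in every other
categorical resolution. In particular, all strongly crepant categorical
resolutions of $X$ are equivalent.}

\pg{} This is the categorical member of a family of conjectures. Bondal and
Orlov \cite{BOicm} and Kawamata \cite{Kaw} predicted that crepant resolutions
of the same variety are derived equivalent, and Van den Bergh \cite{VdBnccr}
extended the prediction to noncommutative crepant resolutions (NCCRs). The
idea of a minimal categorical resolution also comes from \cite{BOicm}. In
dimension three, derived equivalence was proved for projective crepant
resolutions by Bridgeland \cite{Bri} and for NCCRs by Iyama and Wemyss
\cite{IW}; for terminal singularities the two kinds were compared in
\cite{VdBflops,VdBnccr}. For a survey of the evidence in higher dimensions
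see \cite{VdBicm}, and for the existence of categorical resolutions in
general see \cite{KL}. To our knowledge, no variety was previously known to
have two inequivalent strongly crepant resolutions which agree with
$\perf(X)$ over the smooth locus.

\pg{}\label{pg:EL} Our method comes from the work of Evans and Lekili
\cite{EL}. They study the crepant resolution $\YY$ of $\{uv=t_0\cdots t_n\}$
as a family over $R=\C[t_0,\ldots,t_n]$, and identify the endomorphism
algebra $\cA$ of its tilting bundle with an algebra of arcs on a cylinder
with $n+1$ marked points. The braids of the marked points then act
$R$-linearly. Other singularities are reached by a base change
$t_i\mapsto f_i$, under which both the algebra and the braid action persist.
We use this in two opposite ways. First, blowing up the base makes the $f_i$
factorise, so that the marked points split and new braids become available.
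This constructs our categories. Second, along the locus where all the $f_i$
vanish the algebra is constant, however singular that locus is. This forces
rigid objects to be constant there, and lets us tell the categories apart.

\pg{Setting.}\label{pg:setting} Let $B$ be a smooth connected
quasi-projective variety with a line bundle $\LL$, and let $D_0=\{f_0=0\}$
and $D_1=\{f_1=0\}$ be smooth divisors. We assume that:
\begin{itemize}
\item $Z=D_0\cap D_1$ is the union of two smooth connected subvarieties
  $Z_1$, $Z_2$ of codimension two;
\item $N=Z_1\cap Z_2$ is the disjoint union of two nonempty closed sets
  $N_+$ and $N_-$;
\item $D_0$ and $D_1$ are transverse away from $N$, and each point of $N$ has
  \'etale local coordinates $(x,y,z,\ldots)$ in which $D_0=\{z=0\}$ and
  $D_1=\{z+xy=0\}$.
\end{itemize}
Let $X$ be either the hypersurface $\{uv=f_0f_1\}$ in the total space of
$\LL\oplus\LL^{-1}(D_0+D_1)$, or its fibrewise projective closure
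$\{uv=f_0f_1w^2\}$. Its singular locus is the copy of $Z$ given by $u=v=0$,
and blowing up the ideal $(u,f_0)$ near this locus gives a small resolution
$\pi\colon Y\to X$. The open sets
\[U_+=B\setminus N_-,\qquad U_-=B\setminus N_+\]
cover $B$. We say that something happens \emph{over} a subset of $B$ or $X$
if it happens on the preimage of that subset.

\pg{Main Theorem.}\label{thm:main} In this setting there are a resolution
$\tpi\colon\tY\to X$ and $X$-linear admissible subcategories
$\CC_m\subset D^b(\tY)$, $m\in\Z$, with $\CC_0\simeq D^b(Y)$ and with the
following properties.
\begin{enumerate}[A.]
\item \emph{Each $\CC_m$ is a strongly crepant categorical resolution of $X$.
  Over each of $U_+$ and $U_-$, it is equivalent as a categorical resolution
  to the derived category of $Y$.} (See \ref{pg:proofA}.)
\item \emph{The only $X$-linear admissible subcategories of $\CC_m$ are $0$
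  and $\CC_m$.} (See \ref{pg:proofB}.)
\item \emph{Suppose that $X$ is affine, or is projective with $\omega_X^{-1}$
  ample. If $\CC_m$ and $\CC_{m'}$ are equivalent as $\C$-linear triangulated
  categories, then $|m|=|m'|$.} (See Section \ref{sct:count}.)
\end{enumerate}

\pg{Remarks.} (i) Parts A and C, applied to the examples below, disprove the
conjecture. Part B shows that nothing smaller can serve as an $X$-linear
minimal resolution: no nonzero category is equivalent to an $X$-linear
admissible subcategory of both $\CC_0$ and $\CC_1$.

(ii) The equivalences excluded by C need not respect $\tpi^*$, $\tpi_*$ or
any enhancement. By A, the conjecture cannot be repaired by adding to the
definition of a resolution any condition which is Zariski-local on $X$ and
holds for small resolutions.

(iii) For $m\neq0$ the category $\CC_m$ comes neither from a crepant
resolution nor from an NCCR (see \ref{rmk:nccr}). So we do not contradict the
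conjectures of Bondal--Orlov, Kawamata and Van den Bergh about those. We also
make no claim in dimension at most three.

\pg{Example.}\label{exm:affine} Take $B=\A^3$, $f_0=z$ and
$f_1=z+y(y-x^2+1)$. Then $Z$ consists of a line and a parabola which meet at
$(\pm1,0,0)$, and $(y,\,y-x^2+1,\,z)$ are local coordinates at both points.
The theorem applies to the affine fourfold
\[X=\{uv=z(z+y(y-x^2+1))\}\subset\A^5 .\]

\pg{Example.}\label{exm:fano} Take $B=\PP^3$, $\LL=\OO(2)$ and the smooth
quadrics
\[f_0=x_0x_1+x_2^2+x_3^2,\qquad f_1=f_0+x_2x_3 .\]
Then $Z$ consists of two smooth conics which meet at $[1:0:0:0]$ and
$[0:1:0:0]$, and $(x_2,x_3,f_0)$ give local coordinates at both points. Let
$X$ be the conic bundle $\{uv=f_0f_1w^2\}$. Write $H$ for the hyperplane
class of $\PP^3$ and $\xi$ for the class of $\{w=0\}$ in the ambient
$\PP^2$-bundle. Then $u$ and $v$ have class $\xi+2H$, which is globally
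generated and relatively ample. By adjunction
\[-K_X=(3\xi+8H)-(2\xi+4H)=(\xi+2H)+2H,\]
so $X$ is a Fano fourfold. Multiplying $B$ by $\PP^k$ here, or by $\A^k$ in
\ref{exm:affine}, gives examples in every dimension at least four.

\pg{The idea of the construction.} In the picture of \cite{EL}, a point
$b\in B$ corresponds to a cylinder with two marked points of weights $f_0(b)$
and $f_1(b)$. The full twist of these two points should be thought of as a
symmetry supported on $Z$. Away from $N$ we may perform it along $Z_1$ and
not along $Z_2$, and $\CC_m$ is the result of regluing $D^b(Y)$ by the $m$th
power of this partial twist. To exhibit $\CC_m$ inside the derived category
of a variety, we blow up $B$ over $N$. Each marked point splits into four,
and the partial twist extends to a braid in the middle two of the eight
points. This picture is only a guide; the proofs take place on the B-side.

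The geometry is modelled on Hironaka's nonprojective threefold \cite[Appendix
B]{Har}, in which two curves meeting twice are treated differently at their
two intersection points. The twist we use is due to Horja \cite{Horja}. Braid
actions on $\YY$ were constructed by Donovan and Segal \cite{DS}, and twists
along the whole of a possibly singular contraction locus by Donovan and
Wemyss \cite{DW}. Our use of the Serre functor to recognise points follows
Bondal and Orlov \cite{BOrec}.

\section{The varieties}

\pg{Definition of $Y(\Delta_0,\ldots,\Delta_n)$.} Let $B$ be any smooth
quasi-projective variety with a line bundle $\LL$, and let $u$ be the fibre
coordinate of $\LL$ in a local trivialisation. Given effective divisors
$\Delta_0,\ldots,\Delta_n$ with local equations $g_0,\ldots,g_n$, let
$\overline{Y}(\Delta_0,\ldots,\Delta_n)$ be the blow-up of the projective
completion of $\LL$ in the product of the ideals
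\[(u,\,g_0\cdots g_j),\qquad j=0,\ldots,n.\]
Put $v=g_0\cdots g_n/u$, and let $Y(\Delta_0,\ldots,\Delta_n)$ be the open
subset where $u$ and $v$ are finite.

\pg{Lemma.}\label{lma:charts} \emph{Locally on $B$, the variety
$Y(\Delta_0,\ldots,\Delta_n)$ is covered by the charts
\[V_j=\{a_jb_j=g_j\}\subset B\times\A^2,\qquad
  a_j=\frac{u}{g_0\cdots g_{j-1}},\quad b_j=\frac{g_0\cdots g_j}{u},\]
for $j=0,\ldots,n$, and $\overline{Y}(\Delta_0,\ldots,\Delta_n)$ has two
further charts $B\times\A^1$ with coordinates $1/u$ and $1/v$. In both
versions:}
\begin{enumerate}[(a)]
\item \emph{the variety is flat over $B$, is smooth if all the $\Delta_j$ are
  smooth, and its formation commutes with dominant base change;}
\item \emph{replacing consecutive divisors by their sum induces a projective
  birational morphism;}
\item \emph{the rational section $du/u$ of the relative dualising sheaf over
  $B$ has no zeros, and its only poles are simple poles along $u=\infty$ and
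  $v=\infty$.}
\end{enumerate}

\begin{proof}
The blow-up of $B\times\A^1$ in $(u,g_0)$ has the chart $V_0$, on which all
the other ideals are generated by $u$, and a chart $B\times\A^1$ with
coordinate $a_1$, on which they become $g_0\cdot(a_1,g_1\cdots g_j)$. The
description of the charts follows by induction, and it implies (a). Adding
consecutive divisors amounts to forgetting some of the ideals, and does not
change $u$ or $v$; this gives (b). On $V_j$ the relative form $du/u$ equals
$da_j/a_j$, which generates the relative dualising sheaf. This gives (c).
\end{proof}

Locally on $B$, and up to relabelling, $Y(\Delta_0,\ldots,\Delta_n)$ is the
base change of the variety $\YY$ in \ref{pg:EL} along $t_j\mapsto g_j$.

\pg{The small resolution.}\label{pg:small} Return to the setting of
\ref{pg:setting}. We have
\[X=Y(D_0+D_1),\qquad Y=Y(D_0,D_1),\]
where here and below $Y(\cdots)$ is to be read as $\overline{Y}(\cdots)$ if
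$X$ is the projective closure. The morphism $\pi$ is an isomorphism away from
$Z\subset X$. Its scheme-theoretic fibre over a closed point $p\in Z$ is the
curve $C_p\cong\PP^1$ with affine coordinates $b_0$ and $a_1=1/b_0$. Thus
$\pi$ is small and crepant, and $X$ has terminal, hence rational, Gorenstein
singularities. Put
\[S_p=\OO_{C_p}(-1)\in D^b(Y).\]
The closure of the divisor $\{b_0=0\}\subset V_0$ meets each $C_p$
transversely in one point. Its ideal sheaf is a line bundle $\MM$ with
\begin{equation}\label{eq:M}
  \RHom(\MM,S_p)=\C\qquad\text{for all }p\in Z.
\end{equation}

\pg{Lemma.}\label{lma:separate} \emph{There is a projective birational
morphism $\beta\colon\tB\to B$, which is an isomorphism over $B\setminus N$,
such that $\tB$ is smooth and
\[\beta^*D_i=\tD_i+E_1+2E_2,\qquad i=0,1.\]
Here all four divisors are smooth, $E_1$ and $E_2$ lie over $N$, and $\tD_0$
meets $\tD_1$ transversely in the disjoint union of the strict transforms
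$\tZ_1$ and $\tZ_2$.}

\begin{proof}
Blow up $N$, which is locally $\{x=y=z=0\}$. Then blow up the intersection of
the exceptional divisor with the strict transform of $D_0$. Let $E_1$ be the
strict transform of the first exceptional divisor, $E_2$ the second
exceptional divisor, and $\tD_i$ the strict transform of $D_i$. Both centres
are smooth and lie on both strict transforms, and the second lies on the
first exceptional divisor. This gives the smoothness and the multiplicities.

Near $N$, the divisor $\tD_0$ is covered by the chart with coordinates
$(x,y',z',\ldots)$, where $y=xy'$ and $z=x^2z'$, and by the chart obtained by
exchanging $x$ and $y$. In the first chart
\[f_0=x^2z',\qquad f_1=x^2(z'+y').\]
So there $\tD_0$ and $\tD_1$ meet transversely in $\{y'=z'=0\}$, which is the
strict transform of the single branch $\{y=z=0\}$. The other chart contains
only the other branch.
\end{proof}

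\pg{The large resolution.}\label{pg:large} Over $\tB$, with the line bundle
$\beta^*\LL$, define
\[\tY=Y(E_1,E_2,E_2,\tD_0,\tD_1,E_2,E_2,E_1).\]
It is smooth by \ref{lma:charts}(a). Adding up the first four divisors and
the last four gives a projective birational morphism
\[\rho\colon\tY\longrightarrow Y(\beta^*D_0,\beta^*D_1)=Y\times_B\tB
  \longrightarrow Y,\]
which is an isomorphism over $B\setminus N$. Let $\tpi=\pi\rho$, and let
$\omega=\omega_{\tY/X}=\omega_{\tY/Y}$. By \ref{lma:charts}(c), the generic
identification of $\omega_{\tY/\tB}$ with $\rho^*\omega_{Y/B}$ is an
isomorphism everywhere. Hence $\omega$, with its canonical section, is pulled
back from $\omega_{\tB/B}$. The complex
\[Q=\Cone(\OO_{\tY}\to\omega)\]
is therefore the pullback of a perfect complex on $\tB$, and it is supported
over $N$. Since $\rho$ is a proper birational morphism of smooth varieties,
$\rho_*\OO_{\tY}=\rho_*\omega=\OO_Y$ and $\rho_*Q=0$.

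\section{An autoequivalence}

\pg{}\label{pg:horja} We use the following case of Horja's theorem on
EZ-spherical twists \cite{Horja}; see also \cite{Add}. Let $q\colon P\to W$
be a $\PP^1$-bundle over a smooth variety, with a line bundle $\OO_P(1)$ of
degree one on the fibres. Let $i\colon P\to V$ be a closed embedding in a
smooth quasi-projective variety, whose normal bundle $\mathcal{N}$ restricts
to $\OO(-1)^{\oplus2}$ on each fibre. Consider the functor $J$ and its right
adjoint $J^R$ given by
\[J(F)=i_*(q^*F\otimes\OO_P(-1)),\qquad
  J^R(G)=q_*(i^*G\otimes\det\mathcal{N}\otimes\OO_P(1))[-2].\]
\emph{Then $\Cone(JJ^R\to\mathrm{id})$ is an autoequivalence of $D^b(V)$.}

\pg{Definition of $T$.} In $\tY$, the divisors $\tD_0$ and $\tD_1$ correspond
to the charts $V_3$ and $V_4$. Let $P\subset\tY$ be the subvariety over
$\tZ_1$ given by $a_3=0$ in $V_3$ and by $b_4=0$ in $V_4$. It is a
$\PP^1$-bundle $q\colon P\to\tZ_1$ with fibre coordinates $b_3$ and
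$a_4=1/b_3$, and the section $b_3=0$ provides $\OO_P(1)$.

By transversality, $g_3$ and $g_4$ are part of a coordinate system along
$\tZ_1$. So $(a_3,g_4)$ are normal coordinates to $P$ in $V_3$, and
$(g_3,b_4)$ are normal coordinates in $V_4$. They are related by
$(g_3,b_4)=b_3\cdot(a_3,g_4)$, so the normal bundle is $\OO(-1)^{\oplus2}$ on
each fibre. Let $T$ be the autoequivalence of $D^b(\tY)$ provided by
\ref{pg:horja}. Note that no twist is performed along $\tZ_2$.

\pg{Lemma.}\label{lma:T} \emph{The functor $T$ has the following properties.}
\begin{enumerate}[(a)]
\item \emph{$T(G\otimes F)\cong T(G)\otimes F$ whenever $F$ is pulled back
  from $\perf(\tB)$ or $\perf(X)$.}
\item \emph{$T$ commutes with restriction over any open subset of $X$, and is
  an autoequivalence there. In particular, it preserves the objects supported
  over any closed subset of $X$ or $B$.}
\item \emph{$T(\OO_{\tY})\cong\OO_{\tY}$ and $\tpi_*T\cong\tpi_*$.}
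\item \emph{$T\rho^*S_p\cong\rho^*S_p[-2]$ for $p\in Z_1\setminus N$, and
  $T\rho^*S_p\cong\rho^*S_p$ for $p\in Z_2\setminus N$.}
\end{enumerate}

\begin{proof}
The functions $u$ and $v$ vanish on $P$, so both $P\to\tB$ and $P\to X$
factor through $q$. Now (a) is the projection formula, and (b) follows from
flat base change and from \ref{pg:horja} applied over the open subset. A line
bundle of degree $-1$ on the fibres of $q$ has zero pushforward. Hence
$J^R(\OO_{\tY})=0$ and $\tpi_*J=0$, which proves (c).

If $p\in Z_2\setminus N$ then the support of $\rho^*S_p$ misses $P$, so $T$
fixes it. If $p\in Z_1\setminus N$ then $\rho^*S_p=J(\OO_p)$. The complex
$i^!J(\OO_p)$ has cohomology sheaves
$\OO_{C_p}(-1)\otimes\Lambda^l\mathcal{N}$ in degrees $l=0,1,2$. So
$J^RJ(\OO_p)$ is built from the cohomology of $\OO$, $\OO(-1)^{\oplus2}[-1]$
and $\OO(-2)[-2]$ on $\PP^1$, and the unit $\OO_p\to J^RJ(\OO_p)$ has cone
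$\OO_p[-3]$. The counit $JJ^RJ\to J$ is split by the unit, and therefore
$TJ(\OO_p)\cong J(\OO_p[-3])[1]$.
\end{proof}

Properties (a)--(c) pass to all positive and negative powers of $T$.

\section{The categorical resolutions}

\pg{Definition of $\CC_m$.}\label{dfn:C} Let $\KK\subset D^b(\tY)$ be the
kernel of $\rho_*$. Both adjoints $\rho^*$ and $\rho^!$ of $\rho_*$ are fully
faithful, so $\KK$ is admissible and ${}^\perp\KK=\rho^*D^b(Y)$. Every object
of $\KK$ is supported over $N$. Hence
\[\KK=\KK_+\oplus\KK_-,\]
where $\KK_\pm$ consists of the objects supported over $N_\pm$. We twist one
of the two summands:
\[\KK_m=\KK_+\oplus T^m\KK_-,\qquad
  \CC_m={}^\perp\KK_m=\{G:\RHom(G,K)=0\text{ for all }K\in\KK_m\}.\]
By \ref{lma:T}(b), the summands of $\KK_m$ have disjoint supports. They are
thus mutually orthogonal admissible subcategories, and $\KK_m$ is admissible.
It is $X$-linear by the projection formula and \ref{lma:T}(a), so $\CC_m$ is
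$X$-linear too. Clearly $\CC_0=\rho^*D^b(Y)$.

Fix $m$. We compare $\CC_m$ with $D^b(Y)$ using two fully faithful functors
$\Phi_\pm\colon D^b(Y)\to D^b(\tY)$ and their right adjoints $\Psi_\pm$:
\[\Phi_+=\rho^*,\quad\Psi_+=\rho_*,\qquad\qquad
  \Phi_-=T^m\rho^*,\quad\Psi_-=\rho_*T^{-m}.\]
By \ref{lma:T}, these commute with restriction over open subsets of $X$, the
$\Phi_\pm$ remain fully faithful there, and
\begin{equation}\label{eq:compatible}
  \Phi_\pm\pi^*\cong\tpi^*,\qquad\tpi_*\Phi_\pm\cong\pi_* .
\end{equation}

\pg{Lemma.}\label{lma:local}
\begin{enumerate}[(a)]
\item \emph{For $G\in\CC_m$, the counit $\Phi_\pm\Psi_\pm G\to G$ is an
  isomorphism over $U_\pm$.}
\item \emph{For $F\in D^b(Y)$, there is an object of $\CC_m$ isomorphic to
  $\Phi_\pm F$ over $U_\pm$.}
\item \emph{If the support of $F$ lies over $U_\pm$, then
  $\Phi_\pm F\in\CC_m$, and $\RHom(G,\Phi_\pm F)\cong\RHom(\Psi_\pm G,F)$ for
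  all $G\in\CC_m$.}
\end{enumerate}

\begin{proof}
We treat the sign $+$. The argument for $-$ is the same, with $T^m\KK$ and
$T^m\KK_-$ in place of $\KK$ and $\KK_+$.

The cone of the counit is an object $K_+\oplus K_-$ of $\KK$. Both $G$ and
$\rho^*\rho_*G$ are left orthogonal to $\KK_+$, so the cone is too, and
$K_+=0$. Since $K_-$ vanishes over $U_+$, this proves (a). For (b), take the
triangle $G\to\rho^*F\to K$ with $G\in\CC_m$ and $K\in\KK_m$. For the same
reason, the component of $K$ in $\KK_+$ is zero. In (c), the object $\rho^*F$
is orthogonal on both sides to everything supported over $N_-$. It therefore
lies in $\CC_m$, and the formula follows from (a).
\end{proof}

\pg{Proof of Theorem \ref{thm:main}(A).}\label{pg:proofA} Grothendieck
duality gives bifunctorial isomorphisms
\begin{equation}\label{eq:duality}
  \sHom(\HH(F,G),\OO_X)\cong\HH(G,F\otimes\omega),\qquad F,G\in D^b(\tY).
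\end{equation}
As $\KK_m$ is $X$-linear and $X$ is quasi-projective, orthogonality to
$\KK_m$ can be tested with $\HH$ instead of $\RHom$. As $X$ is Gorenstein,
\eqref{eq:duality} then shows that $\CC_m\otimes\omega=\KK_m^\perp$. The
inclusion of ${}^\perp\KK_m$ has a right adjoint and that of $\KK_m^\perp$
has a left adjoint, so $\CC_m$ is admissible. By \eqref{eq:compatible},
$\tpi^*\perf(X)$ lies in the images of both $\Phi_+$ and $\Phi_-$. It is thus
left orthogonal to both summands of $\KK_m$, and $\CC_m$ is a categorical
resolution. The local statement is \ref{lma:local}(a) and (b), together with
\eqref{eq:compatible}.

It remains to prove strong crepancy. Let $F\in\CC_m$, and write
$Q=Q_+\oplus Q_-$ for the decomposition by supports of the complex in
\ref{pg:large}. Both summands are pulled back from $\tB$ and killed by
$\rho_*$. Using \ref{lma:local}(a), \ref{lma:T}(a) and the projection formula,
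\begin{align*}
  F\otimes Q_+&\cong\rho^*\Psi_+F\otimes Q_+\in\KK_+,\\
  F\otimes Q_-&\cong T^m(\rho^*\Psi_-F\otimes Q_-)\in T^m\KK_- .
\end{align*}
So $F\otimes Q\in\KK_m$. For $G\in\CC_m$, the natural map
$\HH(G,F)\to\HH(G,F\otimes\omega)$ is therefore an isomorphism, and
\eqref{eq:duality} says that the identity is a relative Serre functor.\qed

\pg{Proof of Theorem \ref{thm:main}(B).}\label{pg:proofB} Let
$\DD\subset\CC_m$ be an $X$-linear admissible subcategory and $\DD'$ its right
orthogonal. Then $\HH(\DD,\DD')=0$, and $\HH(\DD',\DD)=0$ by strong crepancy.
Hence $\CC_m=\DD\oplus\DD'$. The indecomposable object $\OO_{\tY}$ lies in
one of the summands, say $\DD$, and we show that $\DD'=0$. Objects of $\DD'$
are killed by $\tpi_*$, so they vanish over a dense open subset of $X$.

Let $F$ be a line bundle on $Y$. Choose $G\in\CC_m$ isomorphic to
$\Phi_\pm F$ over $U_\pm$, and let $G'$ be its component in $\DD'$. Over
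$U_\pm$, the object $\Psi_\pm G'$ is a generically zero summand of $F$, so it
is zero. By \ref{lma:local}(a), $G'$ vanishes over $U_\pm$. It follows that,
for any $K\in\DD'$, the complex $\HH(\Phi_\pm F,K)$ vanishes over $U_\pm$,
and so does $\pi_*\sHom(F,\Psi_\pm K)$. This holds for every line bundle $F$,
so $\Psi_\pm K$ vanishes over $U_\pm$. Thus $K$ vanishes over both $U_+$ and
$U_-$.\qed

\section{Rigid objects}

\pg{} Call an object $G\in D^b(\tY)$ \emph{locally presilting} if $\HH(G,G)$
has no cohomology in positive degrees. Equivalently, $\Hom(G,G[i])=0$ for
$i>0$ over every affine open subset of $X$. We use the same term on $Y$, and
over open subsets of $B$. For $F\in D^b(Y)$ and a closed point $p\in Z$, put
\[h^i_F(p)=\dim\Hom(F,S_p[i]).\]

We need the case $n=1$ of the base-change result in \cite[Section 4]{EL},
which builds on Van den Bergh's tilting bundle \cite{VdBflops}. Here
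$R=\C[t_0,t_1]$, the variety $\YY$ is the resolved conifold, and
$\cA=\operatorname{End}(\OO\oplus\OO(1))$. \emph{For any finitely generated
$R$-algebra $S$, the pullback of $\OO\oplus\OO(1)$ to
$\YY_S=\YY\times_{\Spec R}\Spec S$ is a tilting bundle with endomorphism
algebra $\cA\otimes_RS$.}

\pg{Lemma.}\label{lma:rigid} \emph{Let $F\in D^b(Y)$ and $j\in\{1,2\}$.}
\begin{enumerate}[(a)]
\item \emph{The functions $h^i_F$ are upper semicontinuous on $Z_j$, and all
  but finitely many of them are identically zero.}
\item \emph{If $F$ is locally presilting over an open set $U\subset B$, then
  each $h^i_F$ is constant on $Z_j\cap U$.}
\end{enumerate}

\begin{proof}
Since $Z_j$ is irreducible, we may work over a small affine open set
$\Spec S\subset B$, contained in $U$ for part (b). We may also discard the
points where $u$ or $v$ is infinite. Then $X$ is affine and $Y=\YY_S$. Let
$W=Z_j\cap\Spec S$. Both $f_0$ and $f_1$ vanish on $W$, so the restriction of
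$Y$ to $W$ is the product $W\times C$, where $C=\A^1\cup\PP^1\cup\A^1$ is the
central fibre of $\YY$. Its tilting algebra is
\[A\otimes_\C\OO(W),\qquad A=\cA/(t_0,t_1).\]
The restriction $F_W$ of $F$ to $W\times C$ is perfect, so it corresponds to
a bounded complex $(\Pi,d)$ of finitely generated projective modules. Up to a
shift, $\OO_W\boxtimes\OO_{\PP^1}(-1)$ corresponds to $\Sigma\otimes\OO(W)$,
where $\Sigma$ is the one-dimensional $A$-module
$\operatorname{Ext}^1(\OO\oplus\OO(1),\OO_{\PP^1}(-1))$. Up to the same
shift, $\RHom(F,S_p)$ is the fibre at $p\in W$ of
\[M=\Hom_{A\otimes\OO(W)}(\Pi,\Sigma\otimes\OO(W)).\]
This is a bounded complex of vector bundles on $W$, which proves (a).

In case (b), $\RHom(F,F)$ lies in nonpositive degrees. As $Y$ is flat over
$S$, we have $\RHom(F_W,F_W)\cong\RHom(F,F)\otimes^L_S\OO(W)$, which also
lies in nonpositive degrees. So every closed endomorphism of $\Pi$ of degree
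one is exact. We now run the usual Atiyah class argument. Let $\partial$ be a
derivation of $\OO(W)$. The terms of $\Pi$ are summands of free modules, so
they carry $A$-linear operators $\nabla$ satisfying the Leibniz rule for
$\partial$. The commutator $d\nabla-\nabla d$ is a closed module endomorphism
of degree one, and so equals $d\eta-\eta d$ for a module endomorphism $\eta$.
Replacing $\nabla$ by $\nabla-\eta$, we may assume that $\nabla$ commutes
with $d$.

The operator $\varphi\mapsto\partial\circ\varphi-\varphi\circ\nabla$ on $M$
then commutes with the differential and satisfies the Leibniz rule. Thus
every derivation of $\OO(W)$ lifts to each finitely generated module
$H^i(M)$, and the Fitting ideals of these modules are stable under all
derivations. On a smooth connected variety in characteristic zero, the only
such ideals are $0$ and the unit ideal. Hence all the $H^i(M)$ are locally
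free, and the cohomology of the fibres of $M$ has constant dimension.
\end{proof}

\pg{Proposition.}\label{prop:orthogonal} \emph{Let $m\neq0$ and let
$G\in\CC_m$ be locally presilting. Then $\RHom(G,\Phi_\pm S_p)=0$ for all
$p\in Z\cap U_\pm$.}

\begin{proof}
By \ref{lma:local}(a) and the full faithfulness of $\Phi_\pm$ over open sets,
$\Psi_\pm G$ is locally presilting over $U_\pm$. By \ref{lma:local}(c),
\begin{equation}\label{eq:hom}
  \dim\Hom(G,\Phi_\pm S_p[i])=h^i_{\Psi_\pm G}(p),\qquad p\in Z\cap U_\pm .
\end{equation}
The sets $Z_1\cap U_\pm$ and $Z_2\cap U_\pm$ meet along $N_\pm$. So, by
\ref{lma:rigid}(b), this number is independent of $p\in Z\cap U_\pm$; call it
$h^i_\pm$. On the overlap, \ref{lma:T}(d) gives
\begin{equation}\label{eq:gluing}
  \Phi_-S_p\cong\begin{cases}\Phi_+S_p[-2m]&\text{if }p\in Z_1\setminus N,\\
  \Phi_+S_p&\text{if }p\in Z_2\setminus N.\end{cases}
\end{equation}
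Hence $h_+^{i-2m}=h^i_-=h^i_+$ for all $i$. Only finitely many of these
numbers are nonzero, so they all vanish.
\end{proof}

\pg{Remark.}\label{rmk:nccr} The derived category of a crepant resolution of
$X$ is generated by locally presilting objects if the resolution is
projective over $X$: take line bundles. So is the derived category of a sheaf
of NCCRs: take twists of the algebra by line bundles on $X$. The proposition
shows that $\CC_m$ is not so generated when $m\neq0$. In particular, in
Example \ref{exm:affine}, $\CC_m$ is locally the derived category of the NCCR
$\cA\otimes_RS$ but has no tilting object.

\section{Recovering the monodromy}\label{sct:count}

\pg{}\label{pg:L} We now assume that $X$ is affine or Fano, and extract the
number $|m|$ from the triangulated category $\CC_m$. Let $\OO_X(1)$ be the
ample line bundle $\OO_X$ in the affine case and $\omega_X^{-1}$ in the Fano
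case. Let $\bL$ be the autoequivalence of $\CC_m$ given by tensoring with
$\tpi^*\OO_X(1)$. In the Fano case, strong crepancy and Serre duality on $X$
show that $\bL^{-1}[\dim X]$ is the Serre functor of $\CC_m$. Equivalences
commute with Serre functors \cite{BOrec}, so in both cases any equivalence
$\CC_m\to\CC_{m'}$ commutes with $\bL$.

By Serre vanishing, for $k\gg0$ and all $i$ we have
\begin{equation}\label{eq:serre}
  \Hom(G,\bL^kG[i])=H^0\big(X,\HH^i(G,G)\otimes\OO_X(k)\big),
\end{equation}
where $\HH^i$ is the $i$th cohomology sheaf of $\HH$. So $G$ is locally
presilting if and only if the left-hand side vanishes for all $i>0$ and
$k\gg0$. This property is therefore preserved by equivalences.

\pg{Definition of the invariant.} A \emph{null point} of $\CC_m$ is an object
$S$ such that
\begin{itemize}
\item $\Hom(S,S)=\C$, $\Hom(S,S[i])=0$ for $i<0$, and $\bL S\cong S$;
\item $\RHom(G,S)=0$ for every locally presilting $G\in\CC_m$.
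\end{itemize}
Let $\cS$ be the set of isomorphism classes of null points. Give it the
coarsest topology in which the sets
\[V(G)=\{S\in\cS:\Hom(G,S)\neq0\},\qquad G\in\CC_m,\]
are closed, and call a subset \emph{bounded} if it lies in some $V(G)$.
Consider the equivalence relation on $\cS$ generated by membership of a
common bounded irreducible subset, and let $\nu(\CC_m)$ be the number of its
classes. By \ref{pg:L}, equivalent categories $\CC_m$ and $\CC_{m'}$ have the
same invariant $\nu$.

\pg{Lemma.}\label{lma:points} \emph{The category $\CC_0$ has no null points.
For $m\neq0$, the null points of $\CC_m$ are the objects $\Phi_\pm S_p[k]$
with $p\in Z\cap U_\pm$ and $k\in\Z$.}

\begin{proof}
Line bundles on $Y$ are locally presilting, and an object right orthogonal to
all of them is zero. This settles the case $m=0$. For $m\neq0$, the objects
listed lie in $\CC_m$ by \ref{lma:local}(c). They satisfy the first condition
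because $S_p$ does, and the second by \ref{prop:orthogonal}.

Conversely, let $S$ be a null point. By \eqref{eq:serre}, the sheaf
$\HH^0(S,S)$ has length one. It has the identity of $S$ as a section, so $S$
is supported over a single closed point $p\in X$. Choose the sign so that $p$
lies over $U_\pm$. By \ref{lma:local}(a), $S\cong\Phi_\pm F$ for an object
$F$ supported on $\pi^{-1}(p)$. The objects $\tpi^*\OO_X(k)$ are locally
presilting, so $\pi_*F\cong\tpi_*S=0$. In particular $p\in Z$.

The rest is the standard description of the kernel of $\pi_*$; compare
\cite[Section 3]{Bri}. The fibres of $\pi$ have dimension at most one, so
every cohomology sheaf of $F$ has $H^0=H^1=0$. Consider the sheaves supported
on $C_p$ with this property. The image of a map between two of them has it
too, and hence so do the kernel and cokernel. They thus form an abelian
category, which has finite length because its nonzero objects have positive
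multiplicity along $C_p$. A simple object is killed by the maximal ideal of
$p$, which acts by nilpotent endomorphisms. It is therefore a sheaf on
$C_p\cong\PP^1$ without cohomology, and so is $S_p$.

Any two nonzero objects of this abelian category consequently admit a nonzero
map which factors through $S_p$. If the lowest and highest cohomology sheaves
$F^a$ and $F^b$ of $F$ had degrees $a<b$, then
$\Hom(F,F[a-b])=\Hom(F^b,F^a)$ would be nonzero. So $F$ is a shifted sheaf.
As $\Hom(F,F)=\C$, its identity factors through a shift of $S_p$, and
$F\cong S_p[k]$.
\end{proof}

\begin{figure}[htb]
\begin{center}
\begin{tikzpicture}
  \draw[thick] (-1.5,0) to[bend left=40] node[above] {$Z_1$} (1.5,0);
  \draw[thick] (-1.5,0) to[bend right=40] node[below] {$Z_2$} (1.5,0);
  \fill (-1.5,0) circle (2pt) node[left] {$N_+$};
  \fill (1.5,0) circle (2pt) node[right] {$N_-$};
  \draw[->] (0,2.1) -- (0,1.4);
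  \begin{scope}[shift={(0,3)}]
    \draw[thick] (-4.8,0) to[bend right=35] node[below] {$L_2^{k}$} (-2.4,0);
    \draw[thick] (-2.4,0) to[bend left=35] node[above] {$L_1^{k}$} (0,0);
    \draw[thick] (0,0) to[bend right=35] node[below] {$L_2^{k+2m}$} (2.4,0);
    \draw[thick] (2.4,0) to[bend left=35] node[above] {$L_1^{k+2m}$} (4.8,0);
    \foreach \x in {-4.8,-2.4,0,2.4,4.8} {\fill (\x,0) circle (2pt);}
    \node at (-5.4,0) {$\cdots$};
    \node at (5.4,0) {$\cdots$};
  \end{scope}
\end{tikzpicture}
\caption{The singular locus $Z$, and one of the $2|m|$ infinite chains of
null points lying above it.}
\label{fig:chain}
\end{center}
\end{figure}

The next proposition completes the proof of Theorem \ref{thm:main}(C).

\pg{Proposition.} \emph{We have $\nu(\CC_m)=2|m|$.}

\begin{proof}
For $m=0$ the set $\cS$ is empty, so let $m\neq0$. For $k\in\Z$ put
\begin{align*}
L_1^k&=\{\Phi_+S_p[k]:p\in Z_1\cap U_+\}\cup\{\Phi_-S_p[k+2m]:p\in Z_1\cap U_-\},\\
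L_2^k&=\{\Phi_+S_p[k]:p\in Z_2\cap U_+\}\cup\{\Phi_-S_p[k]:p\in Z_2\cap U_-\}.
\end{align*}
Call these sets \emph{lifts}. They cover $\cS$ by \ref{lma:points}, and by
\eqref{eq:gluing} each $L_j^k$ maps bijectively to the closed points of
$Z_j$. Different lifts of the same $Z_j$ are disjoint. The lift $L_1^k$ meets
$L_2^k$ over $N_+$ and $L_2^{k+2m}$ over $N_-$, and meets no other lift. So
the lifts form $2|m|$ infinite chains, as in Figure \ref{fig:chain}. It
suffices to show that each lift is bounded and irreducible, and that each
bounded irreducible set lies in a lift.

Formula \eqref{eq:hom} holds for every $G\in\CC_m$. By \ref{lma:rigid}(a), it
follows that $V(G)$ meets only finitely many lifts, and meets each $L_j^k$ in
a Zariski-closed subset of $Z_j$. The topology on a lift is thus coarser than
the Zariski topology, and so each lift is irreducible.

Use \ref{lma:local}(b) to choose $G_\pm\in\CC_m$ isomorphic to $\Phi_\pm\MM$
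over $U_\pm$. By \eqref{eq:M}, the only element of $V(G_\pm[k])$ above a
point $p\in Z\cap U_\pm$ is $\Phi_\pm S_p[k]$. Since $Z_j\cap U_\pm$ is dense
in $Z_j$, we get
\[V(G_+[k])\supset L_1^k\cup L_2^k,\qquad
  V(G_-[k])\supset L_1^{k-2m}\cup L_2^k .\]
We claim that
\[L_1^k=V(G_+[k])\cap V(G_-[k+2m]),\qquad L_2^k=V(G_+[k])\cap V(G_-[k]).\]
In each case the intersection contains the lift. It has at most one element
above any point of $Z$, because $U_+$ and $U_-$ cover $Z$. Above a point of
the other component which is not in $N$, the two candidates differ by the
shift $[2m]$, by \eqref{eq:gluing}, so there it has no element. This proves
the claim, and shows that each lift is closed and bounded. Finally, a bounded
set is covered by finitely many of these closed sets, so if it is irreducible
then it lies in one of them.
\end{proof}

\end{document}
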